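\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Optimal higher energy bounds in the sum--product problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A\subset\C\setminus\{0\}$ be finite. We prove
\[
d^\times(A)\le |A|^{o(1)}\,\frac{|A\pm A|}{|A|},\qquad
d^+(A)\le |A|^{o(1)}\,\frac{|A/A|}{|A|}.
\]
The Szemer\'edi--Trotter theorem gives only the squares of these ratios. We also show that $a_1a_2a_3=a_4a_5a_6$ has at most $|A|^{3+o(1)}|A\pm A|$ solutions in $A$. All the exponents are best possible. Finally, we find the exact growth of the difference set that optimal bounds of these two kinds force.
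\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For finite $A,B\subset\C$, write $A+B$, $A-B$, $AB$ and $A/B$ for the sets of sums, differences, products and quotients. A statement about $A\pm A$ is asserted for each sign. We write $X\ll Y$ for $X=O(Y)$. The notation $X\lesssim Y$ also allows a fixed power of $\log|A|$, and $X\sim Y$ means $X\lesssim Y\lesssim X$.

Erd\H os and Szemer\'edi \cite{ES} asked for the largest $\sigma$ such that $|A+A|+|AA|\ge|A|^{\sigma-o(1)}$ always holds. For real sets, Elekes \cite{El} obtained $5/4$ and Solymosi \cite{So} obtained $4/3$. Konyagin and Shkredov \cite{KS} passed $4/3$. Later improvements include \cite{Sh,RS,Bl,Cu,ZWZ}, and Jia and Shen \cite{JS} recently reached $1.338794$. Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} showed that the real exponent is less than $2$.

The cited lower bounds beyond $4/3$ all use third moments. Let $r_{A-B}(x)$ and $r_{A/B}(x)$ count the representations of $x$ as a difference and as a quotient, and put
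\[
E_3^+(A,B)=\sum_x r_{A-B}(x)^3,\qquad E_3^\times(A,B)=\sum_x r_{A/B}(x)^3 .
\]
We follow the normalisation of Shakan \cite{Sh}.

\begin{defn}
For finite $A\subset\C^*=\C\setminus\{0\}$, let
\[
d^+(A)=\sup_B\frac{E_3^+(A,B)}{|A||B|^2},\qquad
d^\times(A)=\sup_B\frac{E_3^\times(A,B)}{|A||B|^2},
\]
where $B$ runs over the finite nonempty subsets of $\C$ and of $\C^*$ respectively.
\end{defn}

Both quantities lie in $[1,|A|]$. Bloom \cite{Bl} calls $d^+(A)/|A|$ the \emph{control} of $A$. For real sets, the Szemer\'edi--Trotter theorem gives
\begin{equation}\label{ST}
d^\times(A)\lesssim\Big(\frac{|A\pm A|}{|A|}\Big)^2,\qquad
d^+(A)\lesssim\Big(\frac{|A/A|}{|A|}\Big)^2;
\end{equation}
see \cite[Section 2]{Sh}. These bounds say nothing once the sumset or quotient set has size $|A|^{3/2}$. Our main result removes the squares.

\begin{theorem}\label{third}
For every $\eps>0$ and every finite nonempty $A\subset\C^*$,
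\[
d^\times(A)\ll_\eps|A|^{\eps}\,\frac{|A\pm A|}{|A|},\qquad
d^+(A)\ll_\eps|A|^{\eps}\,\frac{|A/A|}{|A|}.
\]
\end{theorem}

So any power saving over $|A|^2$ in the sumset gives the same saving in the multiplicative third moment, against every $B$. To see that this is optimal, put $L=|A+A|/|A|$ and suppose that $d^\times(A)\ll|A|^\alpha L^\beta$ for all $A$. Arithmetic progressions force $\alpha\ge0$, and geometric progressions force $\alpha+\beta\ge1$. Since $1\le L\le|A|$, Theorem \ref{third} implies every such bound, up to $|A|^\eps$. The same two examples serve for $d^+$.

There is a companion result for six-variable energies. Let $T_3^+(A)$ and $T_3^\times(A)$ count the solutions in $A$ of $a_1+a_2+a_3=a_4+a_5+a_6$ and of $a_1a_2a_3=a_4a_5a_6$.

\begin{theorem}\label{sixth}
For every $\eps>0$ and every finite $A\subset\C^*$,
\[
T_3^\times(A)\ll_\eps|A|^{3+\eps}|A\pm A|,\qquad T_3^+(A)\ll_\eps|A|^{3+\eps}|A/A|.
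\]
\end{theorem}

Geometric and arithmetic progressions respectively attain these bounds, up to $|A|^\eps$. The closest earlier result is the three-fold energy bound on convex curves of Cushman, Demeter and Wu \cite{CDW}. For positive reals it yields the first estimate with $|A+A+A|$ in place of $|A\pm A|$.

\begin{remark}\label{theta}
Call $\theta$ admissible if $|A+A|\gtrsim|A|\,(|A|/d^+(A))^{\theta}$ for all real $A$. The value $11/19$ is admissible \cite{RS,Bl}. Shakan's decomposition \cite[Theorem 1.10]{Sh} turns an admissible $\theta$ into the sum--product exponent $1+\theta/2$. Theorem \ref{third} turns it into $1+\theta/(1+\theta)$, which is $41/30>1.366$ for $\theta=11/19$. We make no attempt to optimise this application.
\end{remark}

Both theorems come from an inequality for Shannon entropy $H$ and mutual information $I$. It says that the difference and the quotient of two nearly independent elements of a set share as much information as one element carries. The set itself may be random and need not be revealed.

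\begin{theorem}\label{main}
For every $\eps>0$ there are $M$ and $N_0$ with the following property. Let $N\ge N_0$ and let $\Omega\subset\C^*$ have at most $N$ elements. Let $Z$ be a random subset of $\Omega$, and let $a\ne b$ be random elements of $Z$. Put
\[
t=\E\log|Z|,\qquad \Delta=2t-H(a,b\mid Z).
\]
Then
\[
I(a-b\,;\,a/b)\ \ge\ t-M\Delta-\eps\log N .
\]
\end{theorem}

With the input to the third moment method known, one can ask how much the method can extract. Shakan \cite[Remark 1.9]{Sh} raised the possibility that $\theta=1$ is admissible, and Bloom \cite[Conjecture 1]{Bl} conjectured that every $\theta<1$ is. We determine the exact exponent for difference sets when both kinds of energy are controlled.

\begin{theorem}\label{limit}
If $d^+(A)\ll1$ and $T_3^+(A)\ll|A|^4$, then $|A-A|\gg|A|^{5/3}$. Conversely, there are arbitrarily large sets of integers with
\[
d^+(A)\ll1,\qquad T_3^+(A)\ll|A|^4,\qquad |A\pm A|\ll|A|^{5/3}.
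\]
\end{theorem}

In particular no $\theta>2/3$ is admissible, so Remark \ref{theta} cannot give an exponent above $7/5$. We do not prove the inequality $|A+A||AA|\gtrsim|A|^3$ envisaged in \cite{Sh}, and we do not improve the Balog--Wooley decomposition.

The proof of Theorem \ref{main} uses no incidence geometry. To our knowledge, the idea of moving a counting problem to a number field and comparing overlaps of $v$-adic balls by the product formula comes from the weak pinned distance theorem \cite{OA}. It is related to Mumford's gap principle \cite{Mu}. Optimising an entropy functional and testing the optimum against perturbations is in the spirit of \cite{GGMT}. The passage from entropy to norm inequalities is the duality of Carlen and Cordero-Erausquin \cite{CC}. The lower bound in Theorem \ref{limit} is the popular difference argument of Schoen and Shkredov \cite{SS}, in the form used in \cite{Cu,CDW}; our contribution there is the example.

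\section{Main entropy inequality}

Fix $0<\eps<1/2$. Take $M$ large in terms of $\eps$, then $N$ large in terms of both, and put $n=\log N$. In this section implied constants depend only on $\eps$.

We may assume that $\Omega$ lies in a number field $K$. Indeed, adjoin to $\mathbb Q[\Omega]$ the inverses of all nonzero elements of the forms $x$, $x-y-x'+y'$ and $xy'-x'y$, with entries in $\Omega$. By the Nullstellensatz this algebra has a homomorphism to $\overline{\mathbb Q}$. It is injective on $\Omega$, on $\Omega-\Omega$ and on $\Omega/\Omega$.

Here is the plan. In an extremal counterexample, the product formula forces every sufficiently spread conditional law of $a$ to be equidistributed in $Z$ at most places of $K$. We then find a small piece of information about $a$ which destroys this equidistribution.

\subsection{An extremal system}

A \emph{system} is a joint law of $(a,b,Z,C)$, where $Z\subset\Omega$, the elements $a\neq b$ lie in $Z$, and the label $C$ takes finitely many values in $\{0,1,2,\dots\}$. Put
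\[
s=a-b,\qquad u=a/b-1 .
\]
Then $s=ub$, and any two of $s,u,b$ determine $(a,b)$. With $t$ and $\Delta\ge0$ as in Theorem \ref{main}, define
\begin{align*}
\psi(c)&=H(a\mid b,Z,C=c)-I(s;u\mid C=c)-\eps H(a,b\mid C=c)-\eps n,\\
\Phi&=\sum_{c\ge1}\P(C=c)\,\psi(c)-M\Delta-\eps t .
\end{align*}
The label $0$ does not appear in the sum.

\begin{prop}\label{Phi}
Every system has $\Phi\le\eps n$.
\end{prop}

Take $C=1$ and use $H(a\mid b,Z)\ge t-\Delta$. The proposition gives $I(s;u)\ge t-(M+1)\Delta-5\eps n$, which is Theorem \ref{main} after renaming constants.

Suppose that the proposition fails. By Carath\'eodory's theorem, the number of labels can be bounded in terms of $|\Omega|$ without changing $\Phi$. Hence $\Phi$ attains its maximum over all systems. Fix a maximiser. Since $\Phi>\eps n$ and $\psi\le n$,
\begin{equation}\label{active}
\P(C\ne0)\ge\eps .
\end{equation}

Let $\nu$ be the law of $a$ given $(b,Z,C)$. Given $Z$, let $\mu$ be the uniform measure on $Z$. For any set $U$ put
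\[
\omega(U)=\P(a,b\in U\mid Z),\qquad
e(U)=\E\Big[1_{C\ne0}\,1_{b\in U}\,\nu(U)\log\frac1{\nu(U)}\ \Big|\ Z\Big].
\]
Let $p=2-\eps$, with conjugate exponent $p'>2$.

\begin{lemma}\label{extremal}
The following hold conditionally on $C=c$, for each $c\ge1$.
\begin{itemize}
\item[(i)] We have $\nu(a)\le N^{-\eps/2}$ with probability at least $1-N^{-\eps/2}$.
\item[(ii)] If $x,x'$ are two different variables among $s,u,b$, and $f$ is real, then
\[
\|\E[f(x)\mid x']\|_{p'}\le\|f(x)\|_p,\qquad
\Var\E[f(x)\mid x']\le(1-\eps)\Var f(x).
\]
The second inequality also holds for $x=s$ and $x'=(b,Z)$.
\end{itemize}
Moreover, for every value of $Z$ and every $U$,
\begin{equation}\label{square}
\omega(U)\le\mu(U)^{2+\eps/M}+e(U)/M .
\end{equation}
\end{lemma}

\begin{proof}
Regard (total mass)$\,\times H(X\mid Y)$ as a function of unnormalised masses. Its derivative in the mass of an atom $(x,y)$ is $-\log\P(x\mid y)$.

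(i) Moving a little mass from an atom $(a,b,Z,c)$ to $(a,b,Z,0)$ cannot increase $\Phi$. With all probabilities conditional on $c$, this gives
\[
-\log\nu(a)-\log\frac{\P(s,u)}{\P(s)\P(u)}+\eps\log\P(a,b)-\eps n\ge0 .
\]
Thus $\nu(a)\le N^{-\eps}\,\P(s)\P(u)/\P(s,u)$. The last ratio has mean at most $1$, so Markov's inequality proves (i).

(ii) Refine the label $c$ by a randomised function $w$ of $(a,b)$. The average of $\psi$ changes by
\[
-I(a;w\mid b,Z)+I(s;w)+I(u;w)-I(a,b;w)+\eps I(a,b;w).
\]
This is at most $0$, and $I(a;w\mid b,Z)=I(a,b;w)-I(b,Z;w)$. Hence
\[
I(s;w)+I(u;w)+I(b,Z;w)\le p\,I(a,b;w).
\]
Let $F(a,b)\ge0$ have mean $1$. Take $w\in\{0,1\}$ with $\P(w=1\mid a,b)=\lambda F$, and let $\lambda\to0$. We obtain
\begin{equation}\label{KL}
D_s+D_u+D_{b,Z}\le pD .
\end{equation}
Here $D$ is the relative entropy of the tilted law $Q=F\,\P$ with respect to $\P$, and the subscripts denote marginals. Note that $D_b\le D_{b,Z}$.

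For positive $f,g$, choose $F$ proportional to $f(x)g(x')$. By \eqref{KL} and Gibbs' inequality,
\begin{align*}
\log\E[fg]&=\E_Q\log f+\E_Q\log g-D\\
&\le(\E_Q\log f-D_x/p)+(\E_Q\log g-D_{x'}/p)\le\log\big(\|f\|_p\|g\|_p\big).
\end{align*}
Duality gives the norm inequality. Next choose $F=1+\lambda(f(x)-\E f(x))$. Then $D=D_x$, so $D_{x'}\le(1-\eps)D_x$. The terms of order $\lambda^2$ give the variance inequality.

For \eqref{square} we may assume that $U\subsetneq Z$ and $\omega(U)>0$. Move a fraction $\lambda$ of each atom $(a,b,Z,c)$ with $a,b\in U$ to $(a,b,U,c)$. If $U$ already occurs as a value of the random set, first treat it as a new value; merging the two values afterwards can only increase $\Phi$. The change in $\Phi$ is $\lambda\P(Z)$ times
\[
-e(U)-M\omega(U)\log\frac{\mu(U)^2}{\omega(U)}-\eps\,\omega(U)\log\mu(U)+o(1)
\]
as $\lambda\to0$. Therefore $\omega(U)\log\big(\omega(U)/\mu(U)^{2+\eps/M}\big)\le e(U)/M$. Now use $x\log(x/y)\ge x-y$.
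\end{proof}

\subsection{The product formula}

For a place $v$ of $K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, and let $d_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. Then $\sum_vd_v\log|x|_v=0$ for $x\in K^*$, and the infinite places have total weight $1$.

A \emph{cell} of level $\tau\in\mathbb R$ at a finite place is a closed ball of radius $e^\tau$. Such balls partition $K$, and we give them counting measure. At an infinite place, embed $K$ in $\C$. A cell of level $\tau$ is then a disc of radius $e^\tau$, with Lebesgue measure on its centre divided by $\pi e^{2\tau}$.

In both cases the cells of level $\tau$ containing $x$ have mass $1$. Those containing both $x$ and $x'\ne x$ have mass
\begin{equation}\label{cell}
\P\big(\log|x-x'|_v+\xi_v\le\tau\big).
\end{equation}
Here $\xi_v=0$ at finite places. At infinite places $\xi_v$ is an auxiliary random variable with a fixed law, independent of everything else, with $\xi_v\ge-\log2$ and $\P(\xi_v>\tau)\le e^{-\tau}$.

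Write $\int dB$ for integration over the cells of a level, over $\tau$, and over $v$ with weights $d_v$. If $\pi,\pi'$ are two laws on pairs of distinct elements of $Z$, then \eqref{cell} and the product formula give
\begin{equation}\label{PF}
\int\big(\pi(B\times B)-\pi'(B\times B)\big)\,dB=0 .
\end{equation}
The integral converges absolutely, since the cells which contain two points of $Z$ and miss another have finite total mass.

For $c\ge1$, let $\sigma_{v,c}$ be the standard deviation of $\log|s|_v$ given $C=c$. Let $\sigma_{v,0}=0$, and put
\[
h=1+\sum_vd_v\,\E\sigma_{v,C},\qquad e_Z=\int e(B)\,dB .
\]
We claim that
\begin{equation}\label{eh}
\E e_Z\ll h .
\end{equation}
Fix $b,Z,C$ and $v$, and let $G$ be the conditional distribution function of $\log|s|_v+\xi_v$. By concavity, the average of $\nu(B)\log(1/\nu(B))$ over the cells of level $\tau$ containing $b$ is at most $G(\tau)\log(1/G(\tau))$. Also
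\[
\int G\log(1/G)\,d\tau=\int_0^1(1+\log y)\,G^{-1}(y)\,dy .
\]
The function $1+\log y$ has mean $0$ and variance $1$ on $(0,1)$. By Cauchy--Schwarz, the integral is at most the standard deviation of the law $G$. Averaging proves \eqref{eh}.

Now let $y$ be any further finite-valued random variable. Let $\nu_y$ be the law of $a$ given $(b,Z,C,y)$, and let $m$ be the total mass of those atoms of $\nu_y$ which have mass at most $N^{-\eps/4}$.

\begin{lemma}\label{equi}
There are numbers $g_Z(B)$, depending only on $Z$ and $B\cap Z$, with $|g_Z(B)-\mu(B)|\le2/M$ and the following property. Given intervals $J_{v,c}$, put
\[
V_{v,c}=\E\Big[\int_{B\ni b,\ \tau\in J_{v,c}}\big(\nu_y(B)-g_Z(B)\big)^2\ \Big|\ C=c\Big],
\]
where the integral is over cells at $v$. Then
\[
\sum_{c\ge1}\P(c)\sum_vd_vV_{v,c}\ll\frac hM+\sum_{c\ge1}\P(c)\,\E[1-m\mid c]\sum_vd_v|J_{v,c}| .
\]
\end{lemma}

\begin{proof}
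Call $Z$ \emph{large} if $|Z|\ge N^{\eps/4}/2$. This holds whenever $m\ge1/2$. For the other $Z$ put $g_Z=\mu$. Fix a large $Z$, let $\vartheta=N^{-\eps/20}$, and abbreviate $\mu(B)$ to $\mu$ inside integrals.

\emph{Step 1: comparison with a uniform pair.} A uniform pair of distinct points of $Z$ lies in $B$ with probability
\[
\omega_0(B)=\mu^2-\frac{\mu(1-\mu)}{|Z|-1}.
\]
If $|B\cap Z|\ge2$, then
\[
\frac{1-\mu}{\mu(|Z|-1)}\le\frac34\big(1-\mu^{\eps/M}\big).
\]
Indeed, when $\mu\le|Z|^{-1/2}$ the left side is at most $1/2$ and $\mu^{\eps/M}\le1/3$. Otherwise the left side is at most $2(1-\mu)|Z|^{-1/2}$, while $1-\mu^{\eps/M}\ge(\eps/M)(1-\mu)$. So \eqref{square} gives, for these cells,
\[
\omega_0(B)-\omega(B)\ge\tfrac14\mu^2\big(1-\mu^{\eps/M}\big)-e(B)/M .
\]
The left side integrates to zero by \eqref{PF}. Hence
\[
\int_{|B\cap Z|\ge2}\mu^2\big(1-\mu^{\eps/M}\big)\le\frac{4e_Z}M,\qquad
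\int|\omega_0-\omega|\le\frac{2e_Z}M .
\]
Since $\omega_0\le\mu^2$ and $1-\omega_0\le2(1-\mu)$, we deduce
\begin{equation}\label{sizes}
\int_{\mu<\vartheta}\omega\ll\frac{e_Z}M,\qquad
\int_{\vartheta\le\mu\le1/2}\mu^2+\int_{\mu>1/2}\big((1-\mu)+(1-\omega)\big)\ll e_Z .
\end{equation}

\emph{Step 2: the marginals.} Let $\gamma$ be the average of the laws of $a$ and $b$ given $Z$. For $U=Z\setminus\{x\}$ we have $\omega(U)=1-2\gamma(x)$ and $e(U)\le\E[\nu(x)\mid Z]\le2\gamma(x)$. So \eqref{square} implies
\begin{equation}\label{marg}
\gamma\ge(1-2/M)\mu .
\end{equation}

Let $\nu_y^\circ$ be the restriction of $\nu_y$ to its atoms of mass at most $N^{-\eps/4}$, and put $\alpha=\frac12\E[1_{m\ge1/2}\,\nu_y^\circ\mid Z]$. Then $\alpha\le\gamma$. Add a multiple of $\mu$ to the pointwise maximum of $\alpha$ and $(1-2/M)\mu$ to obtain a probability measure $\gamma'$. By \eqref{marg} the multiple lies in $[0,2/M]$, so
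\[
(1-2/M)\mu\le\gamma'\le\gamma+2\mu/M,\qquad 0\le\gamma'-\alpha\le\mu .
\]

Thus $\gamma'$ is the mean of the following random probability measure $\Lambda$. For each $(b,C,y)$ with $m\ge1/2$, it equals $\nu_y^\circ/m$ with probability $\frac m2\P(b,C,y\mid Z)$. Otherwise it is the normalisation of $\gamma'-\alpha$. Every atom of $\Lambda$ has mass at most $\delta=4N^{-\eps/4}$.

\emph{Step 3: the variance of $\Lambda$.} Given $\Lambda$, draw two independent points from it, conditioned to be distinct. Let $\pi$ be the resulting law. Given $\Lambda$, the points fail to lie both in $B$ with probability at most $(1-\Lambda(B)^2)/(1-\delta)$. Hence
\[
\pi(B\times B)\ge\E\Lambda(B)^2-4\delta\,\gamma'(Z\setminus B).
\]
Comparing $\pi$ with the law of $(a,b)$ in \eqref{PF} gives
\[
\int_{\mu\ge\vartheta}\Var\Lambda(B)\le\int_{\mu<\vartheta}\omega+
\int_{\mu\ge\vartheta}\big(\omega(B)-\gamma'(B)^2+4\delta\,\gamma'(Z\setminus B)\big).
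\]

When $\vartheta\le\mu\le1/2$, the last integrand is at most $(e(B)+5\mu^2)/M$. This uses \eqref{square} and $4\delta\le\vartheta^2/M$. When $\mu>1/2$, put $U=Z\setminus B$. Then
\[
\omega(B)-\gamma'(B)^2=2\big(\gamma'(U)-\gamma(U)\big)+\omega(U)-\gamma'(U)^2\le\frac{8\mu(U)+e(U)}M .
\]
Both $e(U)$ and $\gamma(U)$ are at most $1-\omega(B)$. Therefore \eqref{sizes} yields
\begin{equation}\label{var}
\int_{\mu\ge\vartheta}\Var\Lambda(B)\ll e_Z/M .
\end{equation}

Put $g_Z(B)=\gamma'(B)$ if $\mu(B)\ge\vartheta$, and $g_Z(B)=0$ otherwise. In the first case,
\[
\E\big[1_{m\ge1/2}\,(\nu_y^\circ(B)/m-g_Z(B))^2\mid Z\big]\le4\Var\Lambda(B),
\]
and $|\nu_y(B)-\nu_y^\circ(B)/m|\le1-m$. In the second case, $\E[1_{b\in B}\,\nu_y(B)^2\mid Z]\le\omega(B)$. Finally, when $m<1/2$ the integrand in $V_{v,c}$ is at most $1\le2(1-m)$. The lemma follows from \eqref{var}, \eqref{sizes} and \eqref{eh}.
\end{proof}

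\subsection{Breaking equidistribution}

We now choose $y$. If $C=0$, let it be constant. If $C=c\ge1$, work conditionally on $c$ and run the following chain. Start with $y_0=s$. Each $y_i$ is a value of one of the variables $s,u,b$. Draw a fresh triple $(s,u,b)$ conditioned on that value, and let $y_{i+1}$ be one of its other two entries, chosen by a fair coin.

Fix $j=j(\eps)$ with $(p/p')^j\le\eps/64$. Let $y$ consist of $y_j$ and the coin tosses.

\begin{lemma}\label{cheap}
Let $c\ge1$. Then $\E[1-m\mid c]\le3N^{-\eps/16}$. Further, fix a place $v$, let $\sigma=\sigma_{v,c}$, and let $X$ be $\log|s|_v$ minus its mean given $c$. Conditionally on $c$ we have $\|X\|_{p'}\ll\sigma$, and there is a function $W$ of $(b,Z,y)$ with
\[
\E[W\mid b,Z]=0,\qquad\|W\|_2\ll\sigma,\qquad\E[WX]\gg\sigma^2 .
\]
\end{lemma}

\begin{proof}
Fix the coin tosses and put $k(s,y)=\P(y\mid s)/\P(y)$. The function $k(\cdot,y)$ is obtained from $1_y/\P(y)$ by $j$ conditional expectations. Each is a contraction from $L^1$ to $L^1$, and from $L^p$ to $L^{p'}$ by Lemma \ref{extremal}(ii). By Riesz--Thorin it is a contraction from $L^q$ to $L^{\tilde q}$ whenever $1\le q\le p$ and
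\[
1-1/\tilde q=(p'/p)(1-1/q).
\]
Starting from $1-1/q=\beta:=(p/p')^j/p$, we get $\|k(\cdot,y)\|_{p'}\le\P(y)^{-\beta}$. There are at most $N^2$ values of $y_j$, so
\[
\E k(s,y)=\sum_y\P(y)\|k(\cdot,y)\|_2^2\le\sum_y\P(y)^{1-2\beta}\le N^{4\beta}\le N^{\eps/16}.
\]
Thus $k\le N^{\eps/8}$ outside an event of probability $N^{-\eps/16}$. Also $\P(y\mid b,Z)\ge N^{-\eps/8}\P(y)$ outside an event of probability $N^{-\eps/8}$. By Bayes' formula and Lemma \ref{extremal}(i),
\[
\nu_y(a)=\nu(a)\,k(s,y)\,\frac{\P(y)}{\P(y\mid b,Z)}\le N^{-\eps/4}
\]
with probability at least $1-3N^{-\eps/16}$. This is the first assertion.

Let $X_s=X$, and let $X_u$ and $X_b$ be the centred versions of $-\log|u|_v$ and $-\log|b|_v$. Since $s=ub$, we have $X_s+X_u+X_b=0$. The variance inequality in Lemma \ref{extremal}(ii) gives
\[
\sigma^2=\|X_u+X_b\|_2^2\ge(1-\sqrt{1-\eps})\big(\|X_u\|_2^2+\|X_b\|_2^2\big).
\]
Now $X=-\E[X_u\mid s]-\E[X_b\mid s]$, so the norm inequality gives $\|X\|_{p'}\ll\sigma$.

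Let $Y_i$ be the value at $y_i$ of the corresponding function $X_s$, $X_u$ or $X_b$. Given everything up to step $i$, the mean of $Y_{i+1}$ is $-Y_i/2$. So $Y=(-1)^jY_j$ satisfies $\E[Y\mid a,b,Z]=2^{-j}X$. Each fresh triple has the original law, so $\|Y\|_2\ll\sigma$. Put $W=Y-\E[Y\mid b,Z]$. By the last sentence of Lemma \ref{extremal}(ii),
\[
\E[WX]=2^{-j}\big(\sigma^2-\Var\E[X\mid b,Z]\big)\ge2^{-j}\eps\sigma^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{Phi}]
We bound $V_{v,c}$ from below. Let $\sigma_0=\sigma_0(\eps)>0$ be the constant chosen in Case 2.

\emph{Case 1: $v$ is finite, or $\sigma=\sigma_{v,c}\ge\sigma_0$.} Here $\|X+\xi_v\|_{p'}\ll\sigma$. Let $X^*$ be $X+\xi_v$ truncated to $[-R\sigma,R\sigma]$. Then
\[
\|X+\xi_v-X^*\|_2\ll R^{1-p'/2}\sigma .
\]
For a large enough $R=R(\eps)$, Lemma \ref{cheap} therefore gives $\E[WX^*]\gg\sigma^2$.

Let $J_{v,c}$ be the interval of length $2R\sigma$ centred at the mean of $\log|s|_v$. We have
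\[
X^*=R\sigma-\int_{-R\sigma}^{R\sigma}1_{X+\xi_v\le\tau}\,d\tau .
\]
By \eqref{cell} and $\E[W\mid b,Z]=0$,
\[
\E[WX^*]=-\E\Big[W\int_{B\ni b,\ \tau\in J_{v,c}}\big(\nu_y(B)-g_Z(B)\big)\Big].
\]
Cauchy--Schwarz now gives $V_{v,c}\gg\sigma$.

\emph{Case 2: $v$ is infinite and $\sigma_{v,c}<\sigma_0$.} Put $\zeta=\eps/100$ and $L=40/\zeta$. Let $\eta$ be a sufficiently small absolute constant times $\zeta/L^2$. Write $D(x,\rho)$ for a closed disc at $v$. Call $x\in Z$ \emph{isolated} if, for some $\rho>0$,
\[
\mu(D(x,\rho/100))\le\eta\quad\text{and}\quad\mu(D(x,L\rho))>1-\zeta .
\]

Let $D_0$ be a disc of least radius $\rho_0$ with $\mu(D_0)>1-\zeta$. Any $\rho$ as above is at least $\rho_0/L$. Cover $D_0$ by $O(L^2)$ sets of diameter at most $\rho_0/(100L)$. Each such set which contains an isolated point has mass at most $\eta$. So the isolated points have $\mu$-mass at most $2\zeta$. By \eqref{marg}, for large $Z$,
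\[
\P(b\text{ is isolated}\mid Z)\le4\zeta+4/M\le\eps/10 .
\]
By Lemma \ref{cheap}, the event that $C\ne0$ and $Z$ is not large has probability at most $6N^{-\eps/16}$.

Put $\rho=\exp\E[\log|s|_v\mid c]$ and $J_{v,c}=[\log(\rho/20),\log(L\rho/2)]$. By the inequalities of Chebyshev and Markov, we can choose $\sigma_0$ so that
\begin{equation}\label{ring}
\nu_y\big\{a:\ |a-b|_v\notin[\rho/2,2\rho]\big\}\le\eta/10
\end{equation}
holds with probability at least $1-\eps/10$ given $c$.

Suppose that \eqref{ring} holds and $b$ is not isolated. There are two possibilities.
\begin{itemize}
\item If $\mu(D(b,\rho/100))>\eta$, take any radius in $[\rho/20,\rho/5]$. On average over the cells of that radius containing $b$, we have $\mu(B)\ge\eta/2$ and $\nu_y(B)\le\eta/10$.
\item If $\mu(D(b,L\rho))\le1-\zeta$, take any radius in $[L\rho/8,L\rho/2]$. On average, $\mu(B)\le1-\zeta$ and $\nu_y(B)\ge1-\eta/10-16/L\ge1-\zeta/2$.
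\end{itemize}
Since $|g_Z-\mu|\le2/M$, the integral in the definition of $V_{v,c}$ is $\gg1$ in both situations.

Combining the cases, each infinite place satisfies
\[
\sum_{c\ge1}\P(c)V_{v,c}\gg\E\big[(1+\sigma_{v,C})1_{\sigma_{v,C}\ge\sigma_0}\big]+
\max\big\{0,\ \P(C\ne0,\ \sigma_{v,C}<\sigma_0)-\eps/4\big\}.
\]
By \eqref{active} this is $\gg1+\E\sigma_{v,C}$. Summing over all places gives
\[
\sum_{c\ge1}\P(c)\sum_vd_vV_{v,c}\gg h .
\]
On the other hand, $|J_{v,c}|\ll\sigma_{v,c}$ at finite places and $|J_{v,c}|\ll1+\sigma_{v,c}$ at infinite places. Lemmas \ref{equi} and \ref{cheap} therefore bound the same sum by $O\big(h/M+N^{-\eps/16}h\big)$. The implied constants depend only on $\eps$, so this is a contradiction for large $M$ and $N$.
\end{proof}

\section{Higher energy estimates}

When $a\ne b$, the pair $(a-b,a/b)$ determines $(a,b)$. So Theorem \ref{main} can be written in either of the forms
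\begin{align}
H(a-b)&\ge t+H(a\mid a/b)-M\Delta-\eps\log N,\label{formA}\\
H(a/b)&\ge t+H(a\mid a-b)-M\Delta-\eps\log N.\label{formB}
\end{align}
We use these with $\Omega=A\cup(-A)$ and $N=2|A|$, which we may assume is large. To treat sums, we apply \eqref{formA} to $(a,-b)$.

\begin{proof}[Proof of Theorem \ref{third}]
Fix $B$ and put $A_z=A\cap zB$, so that $r_{A/B}(z)=|A_z|$. Choose a dyadic $k$ such that the set $P=\{z:k\le|A_z|<2k\}$ satisfies
\[
E_3^\times(A,B)\lesssim|P|k^3 .
\]
If $k<10$, then $|P|k^3\ll|A||B|$ and we are done.

Otherwise choose $z$ uniformly from $P$. Then choose $(a,b)$ uniformly among the pairs in $A_z^2$ with $a\ne\pm b$. For $Z=A_z\cup(-A_z)$ we have $t\ge\log k$ and $\Delta=O(1)$.

The pair $(a/z,b/z)$ lies in $B^2$ and determines $a/b$. Together with $a$, it determines $(z,a,b)$. Hence
\[
\log(|P|k^2)-O(1)\le H(z,a,b)\le2\log|B|+H(a\mid a/b).
\]
By \eqref{formA},
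\[
H(a\mid a/b)\le\log|A\pm A|-\log k+\eps\log N+O_\eps(1).
\]
Thus $|P|k^3\ll_\eps|A|^\eps|A\pm A||B|^2$, uniformly in $B$. This proves the first bound.

For the second, put $A_z=A\cap(z+B)$, use the pair $(a-z,b-z)$, and apply \eqref{formB}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sixth}]
Let $T=T_3^\times(A)$. At most $6|A|^4$ solutions have $a_i=\pm a_{i+3}$ for some $i$. We may assume that these are at most half of all solutions.

For dyadic $\rho$ put $R_\rho=\{x\ne\pm1:\rho\le r_{A/A}(x)<2\rho\}$. This set is closed under inversion. By symmetry and pigeonholing there are $\rho_1\ge\rho_2\ge\rho_3$ such that $\gtrsim T$ solutions have $a_i/a_{i+3}\in R_{\rho_i}$ for $i=1,2,3$.

For such a solution let $z=a_1a_2/a_5=a_4a_6/a_3$. Then
\[
a_1\in X_z:=A\cap zR_{\rho_2},\qquad a_4\in Y_z:=A\cap zR_{\rho_3}.
\]
Pigeonhole again to the set $P$ of those $z$ with $k\le|X_z|<2k$ and $l\le|Y_z|<2l$. Let $G$ be the set of triples $(z,a,b)$ with $z\in P$, $a\in X_z$, $b\in Y_z$ and $a/b\in R_{\rho_1}$. Then
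\[
T\lesssim|G|\rho_2\rho_3\le4|P|kl\rho_2\rho_3 .
\]
Counting solutions according to $z$ also gives $|P|k^2\rho_2^2\le T$ and $|P|l^2\rho_3^2\le T$. Therefore $|G|\sim|P|kl$ and $k\rho_2\sim l\rho_3$, and so $k\lesssim l$. Since $|P|k\rho_2\le|A|^3$, we obtain
\begin{equation}\label{Tk}
T\lesssim|A|^3k\rho_2\le|A|^3k\rho_1 .
\end{equation}

Choose $(z,a,b)$ uniformly from $G$. Let $f(x)$ be the number of solutions of $a_5a_6/(a_2a_3)=x$. A pair $(a,b)$ lies in at most $f(a/b)/(\rho_2\rho_3)$ triples of $G$, so $\P(a,b)\lesssim f(a/b)/T$. Also $\sum_{x\in R_{\rho_1}}\rho_1f(x)\le T$. Gibbs' inequality now gives
\[
H(a\mid a/b)\ge\log\rho_1-O(\log\log N).
\]

Cut each $Y_z$ into $O(1+l/k)$ pieces of size at most $2k$. Let $Z$ consist of $X_z$, the piece containing $b$, and the negative of that piece. Then $k\le|Z|\le6k$, and
\[
H(a,b\mid Z)\ge\log\frac{|G|}{|P|}-\log(1+l/k)-O(1)\ge2\log k-O(\log\log N).
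\]
So $\Delta=O(\log\log N)$, and \eqref{formA} yields $k\rho_1\ll_\eps|A|^{2\eps}|A\pm A|$. With \eqref{Tk} this proves the first bound.

For the second, repeat the argument in the additive group. Exclude the difference $0$ instead of the quotients $\pm1$, and use \eqref{formB}.
\end{proof}

\section{A set with optimal control and few sums}

We begin with the lower bound in Theorem \ref{limit}. Call $x$ popular if $r_{A-A}(x)\ge|A|^2/(10|A-A|)$. At least $7|A|^3/10$ triples $(a,b,c)\in A^3$ have $a-b$, $b-c$ and $c-a$ all popular. By Cauchy--Schwarz they give $\gg|A|^6/E_3^+(A,A)$ distinct triples of differences. Representing each of the three differences in all possible ways shows that
\[
T_3^+(A)\gg\frac{|A|^6}{E_3^+(A,A)}\Big(\frac{|A|^2}{|A-A|}\Big)^3 .
\]
Since $E_3^+(A,A)\le d^+(A)|A|^3$, the lower bound follows.

For the example, let $q$ be an odd prime and let $\mathcal V\cong\mathbb F_q^6$ be the space of symmetric $3\times3$ matrices. Put
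\[
A_0=\{\lambda vv^{T}:\lambda\in\mathbb F_q^*,\ v\in\mathbb F_q^3\setminus\{0\}\}.
\]
Then $|A_0|=q^3-1$ and $A_0=-A_0$. Every element of $A_0\pm A_0$ is singular, so $|A_0\pm A_0|\ll q^5$. An affine line which misses $0$ meets $A_0$ in at most two points, because the other points on the line through two such matrices have rank two.

\begin{lemma}\label{veronese}
For every $B\subset\mathcal V$ we have $E_3^+(A_0,B)\ll q^3|B|^2$. Also $T_3^+(A_0)\ll q^{12}$.
\end{lemma}

\begin{proof}
We count tuples $(x,b_1,b_2,b_3)$ with $b_i\in B$ and $b_i-x=\lambda_iv_iv_i^T\in A_0$.

\emph{Two of the $v_i$ are parallel}, say $v_1$ and $v_2$. The case $b_1=b_2$ contributes at most $q^3|B|^2$. Otherwise $b_1-b_2\in A_0$, which leaves at most $\min(q^3|B|,|B|^2)$ pairs $(b_1,b_2)$, and $x$ lies on the line through them. If $b_3$ is off this line, there are at most two choices of $x$. If $b_3$ is on it, there are at most $q^2$ choices of $(x,b_3)$. The total is $O(q^3|B|^2)$.

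\emph{The $v_i$ are pairwise independent and span a plane $W$.} Then $W$ is the image of $b_1-b_2$. Both $b_3$ and $x$ lie in $b_1+\mathrm{Sym}^2W$, so there are at most $q^3|B|^2$ triples $(b_1,b_2,b_3)$.

On $\mathrm{Sym}^2W$ the $2\times2$ determinant is a nondegenerate quadratic form, and it vanishes at each $b_i-x$. Subtracting these equations gives two linear equations for $x$. They are independent because the $b_i$ are not collinear. The resulting line does not contain $b_1$, since $b_2-b_1$ has rank two. So there are at most two choices of $x$.

\emph{The $v_i$ are independent.} The images of the matrices $b_i-b_j$ determine the lines spanned by the $v_i$, and then $b_1-b_2$ determines $x$. So it suffices to count the triples in $B$ whose differences are all singular. We may assume $|B|\ge q^2$.

Let $\kappa(S)$ be the number of one-dimensional subspaces of $\ker S$. This function is at least $1$ on singular matrices. It is the sum, over the projective points $[v]$, of the indicators of the three-dimensional spaces $\{S:Sv=0\}$. Under the trace pairing, the annihilator of such a space consists of the quadratic forms divisible by the linear form $v$. A nonzero quadratic form has at most two linear factors up to scalars.

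Hence convolution by $\kappa$ has eigenvalue at most $2q^5$ on constants, and its other eigenvalues lie in $[0,2q^3]$. For every $D\subset\mathcal V$ it follows that
\[
\sum_{x,x'\in D}\kappa(x-x')\ll\frac{|D|^2}q+q^3|D|,\qquad
\|\kappa*1_B\|_2^2\ll q^4|B|^2+q^6|B| .
\]
Let $D_b$ be the set of $b'\in B$ with $b-b'$ singular. Then $|D_b|\le(\kappa*1_B)(b)$, so the number of triples is
\[
\ll\sum_{b\in B}\Big(\frac{|D_b|^2}q+q^3|D_b|\Big)\ll q^3|B|^2+q^5|B|\ll q^3|B|^2 .
\]
This proves the first assertion.

The Fourier coefficient of $1_{A_0}$ at a quadratic form $Q$ is $qz(Q)-(q^2+q+1)$, where $z(Q)$ is the number of projective zeros of $Q$. It equals $-1$ when $Q$ has rank one or three. It is $O(q^2)$ for the $O(q^5)$ forms of rank two. Therefore
\[
T_3^+(A_0)\ll q^{-6}\big(q^{18}+q^{17}+q^6\big)\ll q^{12}.\qedhere
\]
\end{proof}

It remains to pass to the integers. Identify $\mathcal V$ with $\{0,\dots,q-1\}^6$, let $\varphi(x)=\sum_{i=0}^5x_iq^i$, and put $A=\varphi(A_0)$. Then $|A|=q^3-1$ and
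\[
|A\pm A|\le2^6|A_0\pm A_0|\ll|A|^{5/3}.
\]

The map $\varphi$ has fibres of bounded size on $\mathbb Z^6\cap[-3q,3q]^6$, and an equality in $\mathbb Z^6$ persists modulo $q$. So Lemma \ref{veronese} and H\"older's inequality give $T_3^+(A)\ll|A|^4$. They also give $E_3^+(A,B)\ll|A||B|^2$ for every $B\subset\{0,\dots,q^6-1\}$.

Split an arbitrary finite $B\subset\C$ first into cosets of $\mathbb Z$, and then into pieces $B_i$ lying in consecutive intervals of length $q^6$. Each $x$ lies in $A-B_i$ for at most two indices $i$. Hence
\[
E_3^+(A,B)\ll\sum_i|A||B_i|^2\le|A||B|^2 .
\]
Thus $d^+(A)\ll1$, which completes the proof of Theorem \ref{limit}. \qed

\end{document}
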